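\documentclass{article}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{d_{\mathrm r}}
\newcommand{\dc}{d_{\mathrm c}}
\newcommand{\df}{d_{\mathrm f}}
\newcommand{\kr}{\kappa_{\mathrm r}}
\newcommand{\osc}[1]{|#1|_{\mathrm o}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\olap}{overlap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Dynamical thresholds for community detection in sparse networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
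\maketitle

\begin{abstract}
We locate the dynamical phase transition of the sparse symmetric stochastic block model, for any number $q$ of groups and any positive connection rates. It occurs exactly at the degree $\dr$ where reconstruction on the Poisson tree becomes possible, as M\'ezard and Montanari predicted. Below $\dr$, Glauber dynamics in equilibrium forgets its initial labels in a bounded number of sweeps. Above $\dr$, the posterior splits into clusters at linear distance from one another, and the dynamics stays in one of them for exponential time. Between $\dr$ and the condensation threshold these clusters are exponentially small, and the same picture holds for the Potts antiferromagnet on an Erd\H{o}s-R\'enyi graph. For large $q$, proper colorings also cluster as soon as $d>\dr$, which is before any vertex freezes.

We deduce a lower bound for Monte Carlo from a random start. Any local chain that samples the labels together with the unknown signal strength $\lambda$ needs exponential time to find the communities, everywhere below the Kesten-Stigum bound $d\lambda^2=1$. At large degree it fails as far as $d\lambda^2\approx(q-1)/(4\log q)$, which for $q\ge11$ is inside the regime where efficient algorithms succeed.
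\end{abstract}

\section{Introduction}

In the stochastic block model each of $n$ vertices receives one of $q$ hidden labels, and two vertices are joined with a probability that depends on whether their labels agree. When the average degree is bounded, the most one can ask for is a labelling correlated with the hidden one. A Bayesian looks for it by sampling the posterior, usually with a Markov chain that changes a few labels at a time. This paper is about when such chains get stuck.

Banks, Moore, Neeman and Netrapalli~\cite{BMNN} showed that, with enough groups, the graph is informative at degrees where no efficient algorithm is known. They asked for a proof that free energy barriers are responsible, and that Monte Carlo from a random start takes exponential time. Behind this lies an older question from spin glass theory: at what degree does a Gibbs measure on a sparse random graph break into clusters that a local chain cannot leave?

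\subsection{Reconstruction, clustering, and the Kesten-Stigum bound}

Let $d$ be the average degree and $\lambda$ the second eigenvalue of the matrix that transmits labels along an edge. There are three thresholds,
\[
\dr\le\dc\le1/\lambda^2 .
\]
Above the Kesten-Stigum bound $1/\lambda^2$~\cite{KS} the communities can be found efficiently~\cite{AS}, and this is conjectured to be optimal~\cite{DKMZ}. Above the condensation threshold $\dc$ they can be found in unlimited time. Above the reconstruction threshold $\dr$, the labels far from the root of a Poisson tree carry information about the root; see~\cite{MSS1} for the first inequality. The three coincide for two groups and, by a recent preprint~\cite{OAI}, for three. They separate when $q$ is large.

The cavity method gives $\dr$ a second meaning. M\'ezard and Montanari~\cite{MM} argued that it is the dynamical, or clustering, transition, and this identification is a basic part of the conjectured phase diagram of random constraint satisfaction problems~\cite{KMRSZ}. Montanari and Semerjian~\cite{MS} proved inequalities between correlation lengths and relaxation times, which force the latter to diverge when reconstruction is possible. Reconstruction on the graph has also been identified with reconstruction on the tree~\cite{GM,CEJKK}. These results do not produce clusters or exponential time scales.

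Clusters have been found by first moment bounds~\cite{ACO} or through frozen variables~\cite{Mol}. For colorings this gives the right leading order as $q\to\infty$, but reconstruction begins strictly before freezing~\cite{SZ}. There are related large-parameter results for $k$-SAT~\cite{WYYZ} and for dense spin glasses~\cite{AMS}. To our knowledge, XORSAT~\cite{AM,IKKM}, where reconstruction and freezing coincide, is the only kind of sparse model in which a shattered phase had been shown to begin exactly at $\dr$.

Most lower bounds for Monte Carlo in planted problems start the chain from a Gibbs measure conditioned to be uninformative~\cite{Jer,BAGJ,FP}. An algorithm cannot in general produce such a start. Results for natural starts are much rarer; see~\cite{CMZ} for planted clique and the discussion in~\cite{DS}.

\subsection{Our contribution}

We prove that the dynamical transition is at $\dr$, for every $q$ and every $\lambda\neq0$ with positive connection rates, assortative or not. For $d>\dr$, all but an exponentially small part of the posterior lies in clusters at linear Hamming distance from one another. For $d<\dr$ there are no such clusters. We also identify the plateau of the autocorrelation function, and show that it persists on all subexponential time scales. Clustering extends to proper colorings whenever reconstruction precedes freezing.

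We then consider a chain that starts from uniformly random labels and samples the signal strength along with them. This is the symmetric version of the usual Bayesian approach~\cite{NS,Pei}, and it includes simulated tempering with likelihood weights. Let $\kr$ be the strength at which reconstruction begins at degree $d$. We show that the chain fails for exponential time whenever
\[
d\,|\lambda|\,\kr<1 .
\]
Since $\kr\le d^{-1/2}$, this covers the whole region below the Kesten-Stigum bound, and it goes beyond that region whenever $\kr<d^{-1/2}$. The condition is the analogue of the threshold that Angelini and Ricci-Tersenghi~\cite{ART} predicted for simulated annealing.

This answers the question of~\cite{BMNN} only for chains that learn the signal strength. We do not prove it for Glauber dynamics quenched directly to the true strength, or for belief propagation.

\section{Definitions and results}

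Fix $q\ge2$ and $d>0$. For $\kappa\in I=[-1/(q-1),1]$ let
\[
K_\kappa(a,b)=1+\kappa\,(q\1_{a=b}-1),\qquad a,b\in[q].
\]
We call $\kappa$ \emph{soft} if it is nonzero and interior to $I$, so that $K_\kappa$ is positive. Under $\P_n$ the labels $\sigma_v$ are independent and uniform, and each edge $uv$ of $G$ is present independently with probability $dK_\lambda(\sigma_u,\sigma_v)/n$. We write $\Q_n$ for the law of $G(n,d/n)$ and $\nu_G$ for the posterior law of $\sigma$.

Let $\bar e_a=e_a-\1/q\in\R^q$, and let $\Pi$ be the projection onto $\1^\perp$. A \emph{field} is an element of $(\R^q)^n$, with inner product $\langle\mu,\mu'\rangle=\frac1n\sum_v\mu_v\cdot\mu'_v$ and norm $\|\cdot\|$. A labelling $x$ gives the field $\bar x=(\bar e_{x_v})_v$. If $\alpha=\alpha(\sigma,x)$ is the matrix of joint label frequencies, with row sums $\alpha_{i\cdot}$ and column sums $\alpha_{\cdot j}$, then
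\[
\olap(\sigma,x)=\max_\rho\sum_i\big(\alpha_{i\rho(i)}-\alpha_{i\cdot}\alpha_{\cdot\rho(i)}\big),
\]
the maximum being over permutations. The threshold $\dc$ is the supremum of the degrees at which every estimator has overlap tending to zero in probability.

\begin{definition}
Take a Galton-Watson tree with $\mathrm{Poisson}(d)$ offspring. Give the root $o$ a uniform label, and broadcast it with transition matrix $K_\lambda/q$. Let $m^R$ be the conditional mean of $\bar e_{\sigma_o}$ given the tree and the labels at depth $R+1$. This is a backward martingale; call its limit $m$. Put
\[
\phi(d,\lambda)=\E|m|^2,\qquad \dr(\lambda)=\inf\{d:\phi(d,\lambda)>0\}.
\]
\end{definition}

Deleting edges at random shows that $\phi$ is nondecreasing in $d$. By symmetry,
\begin{equation}\label{eq:iso}
\E m=0,\qquad \E[\bar e_{\sigma_o}m^\top]=\E[mm^\top]=\frac{\phi}{q-1}\,\Pi .
\end{equation}

Let $X_t$ be Glauber dynamics for $\nu_G$, with each vertex updated at rate one, started from $X_0=\sigma$. Its autocorrelation is $A_n(t)=\E\langle\bar X_0,\bar X_t\rangle$.

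\begin{theorem}\label{thm:dyn}
Let $\lambda$ be soft. If $t_n\to\infty$ and $\log t_n=o(n)$, then
\[
\sup_{d'<d}\phi(d',\lambda)\le\liminf_nA_n(t_n)\le\limsup_nA_n(t_n)\le\phi(d,\lambda).
\]
In particular $A_n(t_n)\to0$ if $d<\dr(\lambda)$. If $d>\dr(\lambda)$, then $\liminf_nA_n(e^{cn})>0$ for some $c>0$.
\end{theorem}

The next theorem also covers planted coloring, which is the case $q\ge3$ and $\lambda=\lambda_*=-1/(q-1)$. Let the freezing threshold $\df$ be the infimum of the $d$ for which $p=(1-e^{-dp/(q-1)})^{q-1}$ has a positive root. Sly and Zhang~\cite{SZ} proved that $\dr(\lambda_*)<\df$ for all large $q$.

\begin{theorem}\label{thm:clusters}
Suppose that $\lambda$ is soft, or that $\lambda=\lambda_*$ and $\dr(\lambda_*)<\df$. Let $d>\dr(\lambda)$. There is a $c>0$ such that, with high probability, there are sets $\cC_1,\dots,\cC_N\subset[q]^n$ with the following properties.
\begin{enumerate}
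\item[(i)] Their union has $\nu_G$-measure at least $1-e^{-cn}$.
\item[(ii)] Labellings in different sets differ at more than $cn$ vertices.
\item[(iii)] For each $j$ there is a field $\mu^j$ with $\|\mu^j\|\le1$ such that $\langle\bar x,\mu^j\rangle\ge c$ for all $x\in\cC_j$.
\item[(iv)] If $d<\dc$, the sets of measure greater than $e^{-cn}$ have total measure $o(1)$.
\end{enumerate}
For soft $\lambda$ and $d<\dr(\lambda)$, with high probability no family satisfies (i)--(iii), whatever the value of $c>0$.
\end{theorem}

\begin{corollary}\label{cor:er}
Let $\lambda<0$ be as in Theorem~\ref{thm:clusters}, let $\dr<d<\dc$, and suppose that $\P_n$ and $\Q_n$ are contiguous. Then (i)--(iv) hold on $G(n,d/n)$ for the Potts measure proportional to $\prod_{uv\in E(G)}K_\lambda(x_u,x_v)$.
\end{corollary}

Contiguity holds for all $d<\dc$ when $\lambda$ is soft~\cite{MSS2}. Both contiguity and non-detectability hold for $d<2\log(q-1)/((q-1)\lambda^2)$~\cite{BMNN}. So for large $q$, the proper $q$-colorings of $G(n,d/n)$ shatter throughout $\dr<d<2(q-1)\log(q-1)$.

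For the last result, put a prior $\varpi$ on the signal strength $\kappa\in I$. It may depend on $n$, provided that $\varpi([-\eps,\eps])\ge e^{-o(n)}$ for each $\eps>0$. The joint posterior of $(x,\kappa)$ is proportional to $\P(G\mid x,\kappa)\,\varpi(d\kappa)$.

\begin{definition}
A \emph{$c$-local sampler} is a Markov chain $(X_t,\hat\kappa_t)$ in discrete time whose steps preserve the joint posterior and change at most $cn$ labels. It starts from a uniformly random $X_0$, with $\hat\kappa_0$ drawn from the conditional posterior given $X_0$.
\end{definition}

The steps may depend on $G$ and $t$ in any way, and need not be reversible or efficient. A chain on labellings with $\kappa$ integrated out is included, since we can redraw $\hat\kappa_t$ after each step. Let $\kr$ be the supremum of $|\kappa|$ over the soft $\kappa$ that have the sign of $\lambda$ and satisfy $d\le\dr(\kappa)$.

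\begin{theorem}\label{thm:mc}
Let $\lambda\in I\setminus\{0,1\}$ satisfy $d|\lambda|\kr<1$; this holds in particular if $d\lambda^2<1$. For every $\eps>0$ there is a $c>0$ such that every $c$-local sampler satisfies, with high probability,
\[
\olap(\sigma,X_t)\le\eps\qquad\text{for all }t\le e^{cn}.
\]
\end{theorem}

The upper bound on $\dc$ in~\cite{BMNN} gives $d\kr^2\le4\log q/(q-1)+o(1)$ as $d\to\infty$ with $q$ fixed. Theorem~\ref{thm:mc} therefore applies up to $d\lambda^2=(q-1)/(4\log q)-o(1)$.

\subsection{Outline of the paper}
Section~\ref{sec:tree} proves a stability property of reconstruction on the tree. Sections~\ref{sec:cover} and~\ref{sec:sprinkle} turn it into a gap on the graph. Section~\ref{sec:clusters} proves Theorems~\ref{thm:dyn} and~\ref{thm:clusters}, and Section~\ref{sec:mc} proves Theorem~\ref{thm:mc}. Appendix~\ref{app:local} contains standard facts on local statistics and dynamics, and Appendix~\ref{app:hard} treats colorings.

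\subsection{Outline of the proofs}
Running belief propagation from a typical labelling $x$ gives an approximate fixed point, with marginals $m(x)$. The aim is a gap: if $y$ is also typical and $m(y)$ is fairly close to $m(\sigma)$, then it is very close. A local chain cannot cross this gap without passing through atypical labellings, which are exponentially unlikely.

We first set aside a small fraction of the edges. Since $\phi$ is monotone, it has a finite derivative at almost every degree. That derivative bounds a susceptibility, so we may assume that the fixed point on the remaining graph is linearly stable on the tree.

Stability on the tree leaves two possibilities open. Two fixed points might differ greatly on a sparse set, where linearization is useless. We exclude this by covering sparse sets with forests. The linearized equation might also have solutions on the finite graph that the tree does not see. We do not exclude these. We only show that they lie near a subspace of dimension $o(n)$, so that there are essentially $e^{o(n)}$ candidates for $m(y)$.

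Now we restore the edges that were set aside. They were generated from $\sigma$, and a union bound shows that they reject every candidate except $m(\sigma)$. The same test rejects nearby fixed points with a larger signal strength. Hence a sampler cannot raise its estimate of the strength beyond $\kr$, and up to that point a first moment bound keeps it away from $\sigma$.

\subsection{Conclusions and future work}
We make no claim about clustering at $d=\dr$. We also do not prove a converse to Theorem~\ref{thm:mc}, which would seem to need fast sampling up to the reconstruction threshold. The main remaining question is the direct quench. A uniformly random labelling then has excess free energy of order $n$, so a barrier alone does not confine the chain.

It would also be interesting to treat non-symmetric models and hypergraphs. We use symmetry to ensure that a new edge is informative in every direction, and to identify the symmetries of the law of $m$.

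\section{Stability on the tree}\label{sec:tree}

Fix a soft $\kappa_0$ and write $K=K_{\kappa_0}$. Messages are vectors in $\R^q$ modulo constants, with the norm $\osc g=\max_ag_a-\min_ag_a$. For a positive matrix $A$, Birkhoff's theorem~\cite{Bir} says that the Lipschitz constant of $g\mapsto\log(Ae^g)$ is
\[
\tau(A)=\tanh\Big(\frac14\max_{a,a',b,b'}\log\frac{A_{ab}A_{a'b'}}{A_{ab'}A_{a'b}}\Big).
\]
Thus $\tau(A^\top)=\tau(A)$, and $\tau(A\diag(e^s)B)\le\tau(A)\tau(B)$. Put $\tau=\tau(K)\in(0,1)$ and $F(g)=\log(Ke^g)$. The map $F$ is bounded, as are its first two derivatives.

Given a graph with labels $y$, define messages on directed edges by
\[
h^0_{u\to v}=\log K(\cdot,y_u),\qquad h^{R+1}_{u\to v}=F\Big(\sum_{w\sim u,\,w\ne v}h^R_{w\to u}\Big).
\]
Let $m^R_v(y)+\1/q$ be the probability vector proportional to $\exp\sum_{w\sim v}h^R_{w\to v}$. On the broadcast tree this agrees with the earlier definition, and the messages converge almost surely as $R\to\infty$.

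Now let $h$ be any family of messages and $\gamma$ a path with $j\ge1$ edges. At its $i$th interior vertex, let $s_i$ be the sum of the messages arriving along edges outside $\gamma$. For $\theta\ge0$ put
\begin{equation}\label{eq:tauhat}
\hat\tau_\gamma=\sup_{\osc{s_i'-s_i}\le\theta}\tau\big(K\diag(e^{s'_1})K\cdots\diag(e^{s'_{j-1}})K\big),
\end{equation}
and put $\hat\tau_\gamma=1$ if $j=0$. These weights are invariant under reversal, submultiplicative under concatenation, and at most $\tau^j$. For $\omega>1$ and $D=2d_0+2$ let
\[
S_k(v)=\sum_{\gamma\text{ from }v,\ |\gamma|\le k}\big(\omega^{|\gamma|}\hat\tau_\gamma^2+D^{-|\gamma|}\big).
\]

\begin{definition}
The pair $(d_0,\kappa_0)$ is \emph{stable} if $d_0>\dr(\kappa_0)$ and there are $\theta>0$ and $\omega\in(1,\tau^{-2}]$ for which $S_\infty(o)$ has all moments finite. Here $S_\infty$ is computed from the limiting messages on the broadcast tree with parameters $(d_0,\kappa_0)$.
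\end{definition}

\begin{proposition}\label{prop:stable}
The pair $(d_0,\kappa_0)$ is stable for almost every $d_0>\dr(\kappa_0)$.
\end{proposition}

The idea of bounding correlations by the derivative of a monotone information quantity is familiar from the area theorem in coding~\cite{MMRU}.

\begin{proof}
Choose $d_0$ at which $\phi(\cdot,\kappa_0)$ has a finite derivative. Condition on the tree and on the tail $\sigma$-field of its labels, and let $\Sigma_w$ be the conditional covariance matrix of $e_{\sigma_o}$ and $e_{\sigma_w}$.

Attach an extra subtree to $w$ and observe its tail, which gives a posterior mean $m'$ at its own root. Relative to its unconditional law, this observation has likelihood $\ell(b)=1+q\kappa_0m'(b)$ given $\sigma_w=b$. By Bayes' rule the posterior mean at $o$ changes by
\begin{equation}\label{eq:bayes}
m^{+w}-m=q\kappa_0\,\Sigma_wm'/Z,
\end{equation}
where $Z\le q$ is the posterior mean of $\ell(\sigma_w)$. The true law of $m'$ is its unconditional law weighted by $Z$. By~\eqref{eq:iso}, the expected gain in $|m|^2$ is therefore
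\begin{equation}\label{eq:gain}
\E|m^{+w}-m|^2\ge\frac{q\kappa_0^2\,\phi(d_0,\kappa_0)}{q-1}\,\|\Sigma_w\|_F^2 .
\end{equation}

A tree of mean $d_0+t$ contains a tree of mean $d_0$ with $\mathrm{Poisson}(t)$ such subtrees attached at each vertex. Keep only those attached within depth $k$. Data processing and Fatou's lemma, as $t\downarrow0$, give $\E\sum_{|w|\le k}\|\Sigma_w\|_F^2\le C\,\partial_d\phi(d_0,\kappa_0)$, with $C$ independent of $k$.

Consider a $w$ at depth $j\geq1$ that has no children, and suppose that $o$ has only one child. The conditional law of $(\sigma_o,\sigma_w)$ is then proportional to the matrix $A_j$ in~\eqref{eq:tauhat} with $s'_i=s_i$. This matrix begins and ends with $K$, so its entries are within a constant factor of one another. Each cross-ratio has logarithm $O(\|\Sigma_w\|_F)$, and hence $\tau(A_j)\le C\|\Sigma_w\|_F$. By the Mecke formula for the Poisson tree,
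\[
\sum_jd_0^{\,j}\,\E\,\tau(A_j)^2<\infty .
\]
Here the labels along the path form a Markov chain, and the $s_i$ are conditionally independent given those labels.

Choose $j_0$ with $d_0^{\,j_0}\E\tau(A_{j_0})^2<1/2$. By dominated convergence the same holds for $\hat\tau$ when $\theta$ is small. By symmetry, the law of the weight of a segment does not depend on the label at its top. Splitting paths into segments of length $j_0$ now gives $\E S_\infty(o)<\infty$, for any $\omega\le\tau^{-2}$ with $\omega^{j_0}<2$.

For higher moments, let $W(\gamma)$ denote either $\omega^{|\gamma|}\hat\tau_\gamma^2$ or $D^{-|\gamma|}$. Both are submultiplicative and at most one. The union of $p$ paths from $o$ splits into at most $2p$ segments, by cutting at endpoints and branch points. The product of the weights of the paths is at most the product of the weights of these segments. The Mecke formula and symmetry factor the expectation over the segments. There are finitely many shapes for each $p$, so $\E(\sum_\gamma W(\gamma))^p<\infty$.
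\end{proof}

\section{Counting nearby fixed points}\label{sec:cover}

From now on $(d_0,\kappa_0)$ is stable. The results of this section are deterministic.

\begin{definition}
A multigraph on $n$ vertices is \emph{tame}, with constant $C_0$, if it has at most $C_0^\ell n$ paths and $C_0^\ell\log n$ cycles of each length $\ell$, and if every set of $s\le n/C_0$ vertices spans at most $s+C_0s/\log(n/s)$ edges.
\end{definition}

All of our random graphs are tame with high probability, for a $C_0$ that depends only on $q$ and $d$ (Lemma~\ref{lem:tame}). Subgraphs of tame graphs are tame. In a tame graph $\sum_v\deg(v)^2=O(n)$. By Cauchy-Schwarz, a set of $cn$ vertices therefore meets $O(\sqrt c\,n)$ edges, and its neighborhood of any fixed radius is small when $c$ is small.

A labelling is \emph{$\xi$-typical} for a random labelled tree if the empirical law of its labelled balls of radius $\lfloor1/\xi\rfloor$ is within total variation distance $\xi$ of the law on the tree. In this section the tree is the broadcast tree with parameters $(d_0,\kappa_0)$.

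\begin{proposition}\label{prop:cover}
There is an $\eps_0>0$ with the following property. For every $\rho>0$ and all large $R$ there is a $\xi>0$ such that, for every tame graph $H$ and every field $z$, the set
\[
\{m^R(y):y\text{ is $\xi$-typical and }\|m^R(y)-z\|\le2\eps_0\}
\]
can be covered by $e^{o(n)}$ balls of radius $\rho$, uniformly in $H$ and $z$.
\end{proposition}

The proof halves the radius repeatedly. Consider families $h$ of messages with values in the closure of the range of $F$, and put $\|h\|^2=\frac1n\sum_e\osc{h_e}^2$. For $e=u\to v$ let
\[
g_e=\sum_{w\sim u,\,w\ne v}h_{w\to u},\qquad \res_e=\osc{h_e-F(g_e)} .
\]
Given $\eps>0$, put
\[
k=\lceil a\log(1/\eps)\rceil,\qquad L=\eps^{-b},\qquad\Lambda=\eps^{-\beta}.
\]
Here $a=\min\{1/(4\log D),1/(7C_0)\}$ and $b=\min\{1/2,\frac a4\log\omega\}$, so that $\omega^{-k}\le\eps^{4b}$. The constant $\beta>0$ will be much smaller than $b$. Call $h$ \emph{$\eps$-regular} if $\sum_e\res_e^2\le\eps^{20}n$ and at most $\eps^{20}n$ vertices have $S_k(v)>\Lambda$.

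\begin{lemma}\label{lem:scale}
Let $\eps$ be a sufficiently small constant, let $H$ be tame, and let $h$ be $\eps$-regular. There is a subspace of dimension $o(n)$ that comes within $\eps/10$ of $h'-h$ for every $\eps$-regular $h'$ with $\|h'-h\|\le\eps$.
\end{lemma}

\begin{proof}
We write $\lesssim$ for an inequality up to a constant times an absolute power of $\Lambda$. This absorbs powers of $k$. The norm $\|\cdot\|_2$ is unnormalized, and the weights $\hat\tau$ always refer to $h$.

Call $v$ bad if $S_k(v)>\Lambda$, or $v$ lies on a cycle of length at most $k$, or some edge into $v$ has $\res_e>\theta$. Bad vertices meet $O(\eps^{10}n)$ edges. Let $H_0$ be the graph that remains when they are deleted. It has girth greater than $k$. Each of its vertices starts at most $\Lambda D^j$ paths of length $j\le k$ in $H$.

Put $\Delta=h'-h$. For $v\in H_0$ let $\delta_v$ be the sum of $\osc{\Delta_e}$ over the edges of $H$ into $v$. Then $\delta_v\lesssim1$ and $\|\delta\|_2^2\lesssim\eps^2n$. Define
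\[
A=\{v:\delta_v>\eps^{1/2}\},\qquad B=\{v:\delta_v>\theta\}\subset A .
\]
Steps 1--4 show that $A$ carries little of the norm of $\delta$. Step 5 linearizes.

\smallskip\noindent\emph{Step 1: operators on forests.}
Consider a forest contained in $H_0$ or in its universal cover. For $j\le k$, let $\cK_j(u,v)$ equal $\hat\tau_\gamma$ if $u$ and $v$ are joined by a path $\gamma$ of length $j$, and zero otherwise. We claim that
\begin{equation}\label{eq:haagerup}
\|\cK_j\|\le(j+1)\Lambda\,\omega^{-j/2}.
\end{equation}
This is a form of Haagerup's inequality~\cite{Haa}. Root each component. Let $U_i(w,u)$ be the weight of the path from $u$ to $w$ if $w$ is the $i$th ancestor of $u$, and zero otherwise. The rows of $U_i$ have disjoint supports, so $\|U_i\|^2\le\Lambda\omega^{-i}$. Splitting each path at its highest vertex gives $\cK_j\le\sum_iU_i^\top U_{j-i}$ entrywise, which proves the claim.

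\smallskip\noindent\emph{Step 2: covering by forests.}
Let $U$ be the set of vertices within distance $k$ of $A$ in $H_0$. Then $|U|\lesssim\eps D^kn$, so $|U|\le\eps^{1/2}n$. By tameness, any $s$ vertices of $U$ span at most $s+s/(3k+3)$ edges.

We color the edges of $H_0[U]$ with $k+1$ colors so that each cycle contains every color, as in~\cite{NOZ}. Repeatedly delete vertices of degree at most one, coloring their edges arbitrarily. A remaining component is either a cycle, or splits into at most $3(e-s)\le s/(k+1)$ threads, where $s$ and $e$ count its vertices and edges. (A thread is a maximal path whose interior vertices have degree two; its ends may coincide.) In either case there is a cycle component or a thread with at least $k+1$ edges. Give it all the colors, delete it, and continue.

Omitting one color leaves a forest, and each path of length at most $k$ lies in one of these $k+1$ forests. Redefine $\cK_j$ by summing over the paths of length $j$ in $H_0[U]$. Then $\|\cK_j\|\lesssim\omega^{-j/2}$.

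\smallskip\noindent\emph{Step 3: a nonlinear bound.}
Define $\tilde\tau_\gamma$ as in~\eqref{eq:tauhat}, but allow a perturbation of size $\delta_w$ at each interior vertex $w$. Then $\tilde\tau_\gamma\le\tau^{|\gamma|}$, and $\tilde\tau_\gamma\le\hat\tau_\gamma$ if the interior of $\gamma$ avoids $B$. Let $r_u$ be the sum of the residuals of $h$ and $h'$ on the edges into $u$, plus a large constant times the number of bad neighbors of $u$. Then $\|r\|_2^2\lesssim\eps^{10}n$.

Let $Z$ be any set of vertices of $H_0$, and let $z_u$ count the neighbors of $u$ in $Z$. For $v\in H_0-Z$,
\begin{equation}\label{eq:telescope}
\delta_v\le\sum_{|\gamma|=k}\tilde\tau_\gamma\,\delta_u+\sum_{|\gamma|<k}\tilde\tau_\gamma\,(r_u+Cz_u),
\end{equation}
where $\gamma$ ranges over the paths in $H_0-Z$ that end at $v$, and $u$ is the start of $\gamma$.

To see this, work outward from $v$. At a vertex $u$, replace the incoming messages of $h$ by those of $h'$ one at a time. During each replacement, the sum of the other incoming messages is within $\delta_u$ of its value under $h$. If the sender is bad or lies in $Z$, use the boundedness of messages. Otherwise replace $h_e$ and $h'_e$ by $F(g_e)$ and $F(g'_e)$, at the cost of the residuals, and continue at the sender. The composite map from $u$ to $v$ always has Lipschitz constant at most $\tilde\tau_\gamma$. Stopping at depth $k$ gives~\eqref{eq:telescope}.

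\smallskip\noindent\emph{Step 4: the large values.}
In each forest from Step 2, we can delete at most $|B|/L$ vertices so that every component contains at most $L$ points of $B$. Indeed, repeatedly delete a lowest vertex whose remaining subtree contains more than $L$ of them. Let $Z$ be the union of the deleted sets, so $|Z|\lesssim|B|/L$. In $H_0[U]-Z$, at most $(k+1)L$ paths of length at most $k$ lead from any given vertex to $B$.

Let $\tilde\cK_j$ be the operator with weights $\tilde\tau$ on $H_0[U]-Z$. Split each path at its first and last interior points in $B$, if it has any. The two outer pieces are bounded by the operators $\cK$. A middle piece of length $i$ is bounded by a matrix with row and column sums at most $(k+1)L\tau^i$. Since $\tau\le\omega^{-1/2}$, we get $\|\tilde\cK_j\|\lesssim L\omega^{-j/2}$.

Apply~\eqref{eq:telescope} at each $v\in B\setminus Z$. The terms involving $\delta$ and $r$ have squared norm $\lesssim L^2(\omega^{-k}\eps^2+\eps^{10})n\lesssim\eps^{2+2b}n$. For the terms involving $z$ we use the $\ell^1$ norm. For any $u$ and $j$, the sum of $\tau^{|\gamma|}$ over the paths from $u$ to $B$ under consideration is $\lesssim D^j+L\tau^j$. With $j=\lfloor\log L/(2\log D)\rfloor$ this is $\lesssim L^{1-c_1}$, for a constant $c_1=c_1(\tau,D)>0$. Also $\sum_uz_u\lesssim|B|/L$. Since $\delta_v>\theta$ on $B$, Markov's inequality gives
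\[
|B|\lesssim|B|L^{-c_1}+\eps^{2+2b}n .
\]
Take $\beta$ small compared with $bc_1$. The first term is then absorbed, and $|B|\lesssim\eps^{2+2b}n$.

Now apply~\eqref{eq:telescope} again, with $Z=B$ and $v\in A\setminus B$. This time $\tilde\tau\le\hat\tau$ on every path, so Step 2 gives
\begin{equation}\label{eq:large}
\sum_{v\in A}\delta_v^2\lesssim\omega^{-k}\eps^2n+\eps^{10}n+|B|\lesssim\eps^{2+2b}n .
\end{equation}

\smallskip\noindent\emph{Step 5: linearization.}
On the directed edges of $H_0$ define $(J\Delta)_{u\to v}=F'(g_{u\to v})\sum_w\Delta_{w\to u}$, where $w\neq v$ ranges over the neighbors of $u$ in $H_0$. Taylor's theorem gives $\Delta=J\Delta+E$, with
\[
\osc{E_{u\to v}}\le C\big(\min\{\delta_u,\delta_u^2\}+r_u+r_v\big).
\]
By~\eqref{eq:large} and the definition of $A$, $\|E\|_2^2\lesssim\eps^{2+2b}n$. Iterating,
\begin{equation}\label{eq:iterate}
\Delta=J^k\Delta+\sum_{j<k}J^jE .
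\end{equation}

The contribution of a path $\gamma$ to $J^j$ is the derivative of the composite map along $\gamma$, with each $s_i$ shifted by a residual. These residuals are at most $\theta$, so the contribution has norm at most $\hat\tau_\gamma$. By~\eqref{eq:haagerup}, the lift of $J^j$ to the universal cover of $H_0$ has Euclidean operator norm at most some $N_j\lesssim\omega^{-j/2}$.

The graph $H_0$ has bounded degree and $o(n)$ cycles of each fixed length. So for every fixed $p$, the sum of the $2p$th powers of the singular values of $J^j$ is at most $CnN_j^{2p}+o(n)$, with $C$ independent of $p$. Hence only $o(n)$ singular values exceed $2N_j$. In other words, $J^j$ is the sum of an operator of norm at most $2N_j$ and an operator of rank $o(n)$.

By~\eqref{eq:iterate}, $\Delta$ lies within $\|\cdot\|$-distance $\lesssim\eps^{1+b}$ of the sum of these low-rank ranges, which depends only on $h$. The edges outside $H_0$ contribute $O(\eps^5)$. For small $\beta$ and $\eps$ the total is below $\eps/10$.
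\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
On the tree the messages converge, and $\P(S_\infty(o)\ge\Lambda)\le\eps^{21}$ for small $\eps$, by stability. So for each small $\eps$, the messages $h^R(y)$ of a $\xi$-typical $y$ are $\eps$-regular once $R$ is large and $\xi$ is small.

Next we compare marginals with messages. We have $\|m-m'\|^2\le C\|h-h'\|$. Conversely, let $f_v$ be the sum of the messages into $v$. Then $\osc{f_v-f'_v}\le e^{C\deg(v)}|m_v-m'_v|$, and contraction along an edge gives
\[
(1-\tau)\big(\osc{\Delta_{u\to v}}+\osc{\Delta_{v\to u}}\big)\le\osc{f_u-f'_u}+\osc{f_v-f_v'}+\text{residuals}.
\]
Fix a small $\eps_1$ to which Lemma~\ref{lem:scale} applies. By tameness there is an $\eps_0$ such that $\|m-m'\|\le4\eps_0$ implies $\|h-h'\|\le\eps_1$, provided that the residuals are small. So the message families in question lie in an $\eps_1$-ball around one of them.

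By Lemma~\ref{lem:scale} and a volume bound in the subspace, the typical families in such a ball are covered by $e^{o(n)}$ balls of half the radius. We can center these at typical families. A bounded number of repetitions reaches any prescribed radius.
\end{proof}

\section{Sprinkling}\label{sec:sprinkle}

For Theorem~\ref{thm:mc} we need two labellings at once, the true one and the sampler's. Fix a background strength $\lambda\in I\setminus\{1\}$ and a background labelling $\sigma$, whose groups $V_i$ have sizes $n/q+o(n)$. Let $\P^{\sigma,x}_\kappa$ be the law of the multigraph with independent Poisson edge multiplicities of mean
\[
\frac dn\,K_\lambda(\sigma_u,\sigma_v)K_\kappa(x_u,x_v).
\]
On simple graphs with $O(n)$ edges, Poisson and Bernoulli probabilities agree up to constant factors, so we may compute with the former. Say that $x$ is \emph{$\eta$-balanced} if $\|\alpha(\sigma,x)-\1\1^\top/q^2\|_F\le\eta$.

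Let $d_0<d$. Let $\kappa_1,\kappa_2\in I$ have the sign of $\kappa_0$, with $|\kappa_0|\le|\kappa_1|\le|\kappa_2|$. To \emph{dilute} a graph with probability $p$, keep each edge with probability $p$. Then add independent Poisson edges, with means proportional to $K_\lambda(\sigma_u,\sigma_v)$, to bring the degree parameter to $d_0$.

Let $H_1$ be the dilution of $G$ with $p_1=d_0\kappa_0/(d\kappa_1)<1$, and let $H_2$ be the dilution of $H_1$ with $p_2=\kappa_1/\kappa_2$. Let $G'$ consist of the edges of $G$ that were not kept in $H_1$. If $G\sim\P^{\sigma,x}_{\kappa_i}$, then $H_i$ follows the same model with parameters $(d_0,\kappa_0)$. Also $G'$ is independent of $(H_1,H_2)$ given the labels.

Let $\Gamma$ be the union of all these edges, each marked by the graphs that contain it. For asymptotically balanced $x$, the local limit of $(\Gamma,\sigma,x)$ under $\P^{\sigma,x}_\kappa$ is a marked Poisson tree carrying independent broadcasts of $\sigma$ and $x$. ``Typical for $\kappa$'' refers to this tree. Write $m_i(y)$ for the field $m^R(y)$ computed on $H_i$, always with the matrix $K=K_{\kappa_0}$.

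Put $\psi=\phi(d_0,\kappa_0)/(q-1)$, and decrease $\eps_0$ so that $\eps_0^2\le\psi/q$. Note that $\eps_0$ does not depend on $\kappa_2$.

\begin{definition}
Given $\zeta,R,\xi$, the labelling $x$ is \emph{isolated} if every $y$ that is $\xi$-typical for $\kappa_2$ and has $\|m_2(y)-m_1(x)\|\le\eps_0$ satisfies
\[
\|m_2(y)-m_1(x)\|\le\zeta\quad\text{and}\quad|\kappa_2-\kappa_1|\le\zeta .
\]
\end{definition}

Thus if $|\kappa_2-\kappa_1|>\zeta$, isolation means that no such $y$ exists.

\begin{proposition}\label{prop:isolate}
For every $\zeta>0$ and all large $R$ there are $\xi,\eta,c>0$ such that the following holds for large $n$. Let $x$ be uniformly random and $G\sim\P^{\sigma,x}_{\kappa_1}$. The probability that $\Gamma$ is tame, $x$ is $\eta$-balanced, and $x$ is not isolated is at most $e^{-cn}$.
\end{proposition}

\begin{proof}
We choose a small $\rho$, then a large $T$, a large $R$, a small $\xi$, and a smaller $\eta$. We work on the event that $\Gamma$ is tame and $x$ is $\eta$-balanced, and discard events of exponentially small probability. For fields $\mu,\mu'$ put
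\[
C_i(\mu,\mu')=\frac qn\sum_{v\in V_i}\mu_v{\mu'_v}^{\top}.
\]

\smallskip\noindent\emph{The candidates.}
We want a list of candidates that knows $m_1(x)$ but nothing more about $x$. Run heat-bath dynamics for the weight $\prod_{uv\in H_1}K(x_u,x_v)$ for time $T$, starting from $x$, and call the result $\tilde x$. Let $z$ be the mean of $\bar X_T$ for the same dynamics started from $\tilde x$. By Lemmas~\ref{lem:local} and~\ref{lem:dyn}(a), we may assume that $x$ is $\xi$-typical for $\kappa_1$, that $\tilde x$ is $\xi$-balanced, and that
\begin{equation}\label{eq:z}
\|z-m_1(x)\|\le\rho .
\end{equation}
Apply Proposition~\ref{prop:cover} to $H_2$ and $z$. It gives a set $\mathcal N$ of $e^{o(n)}$ bounded fields that depends only on $(H_1,H_2,\tilde x)$. Every $y$ in the definition of isolation has $m_2(y)$ within $\rho$ of $\mathcal N$.

For $\xi$-balanced $x$, the probability of $H_1$ given $x$ equals $e^{O(\xi n)}\prod_{uv\in H_1}K(x_u,x_v)$ times a factor that does not depend on $x$. The dynamics is reversible for this product, and $H_2$ depends only on $H_1$. So on the event that $x$ and $\tilde x$ are both $\xi$-balanced, exchanging their roles changes probabilities by a factor $e^{O(\xi n)}$.

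After the exchange, $x$ is generated by running the dynamics from $\tilde x$, and $\bar x$ has conditional mean $z$. Lemma~\ref{lem:dyn}(b) applies, with an exponent that does not depend on $\xi$. For small $\xi$, a union bound and~\eqref{eq:z} therefore give
\begin{equation}\label{eq:replace}
C_i(\bar x,\mu)=C_i(m_1(x),\mu)+O(\rho)\qquad\text{for all $i$ and all }\mu\in\mathcal N .
\end{equation}

\smallskip\noindent\emph{The test.}
For $i\ne j$ put
\[
Y_{ij}(\mu)=\frac{q^2}{nd(1-p_1)(1-\lambda)}\sum_{uv\in G',\ u\in V_i,\ v\in V_j}\mu_u\cdot\mu_v .
\]
Given $(x,\tilde x,H_1,H_2)$ and $\mu$, this is a compound Poisson sum with bounded terms. Since $K_\kappa(a,b)=1+q\kappa\,\bar e_a\cdot\bar e_b$, its mean is
\begin{equation}\label{eq:mean}
\mu^{(i)}\cdot\mu^{(j)}+q\kappa_1\big\langle C_i(\bar x,\mu),C_j(\bar x,\mu)\big\rangle_F+o(1),
\end{equation}
where $\mu^{(i)}=\frac qn\sum_{v\in V_i}\mu_v$. By Chernoff's bound, $Y_{ij}(\mu)$ is within $\rho$ of its mean for all $\mu\in\mathcal N$. By tameness, all the quantities in~\eqref{eq:replace} and~\eqref{eq:mean}, and $Y_{ij}$ itself, are Lipschitz on bounded fields. So these estimates also hold, with error $O(\rho)$, for $\mu=m_2(y)$.

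On the other hand, $y$ is typical for $\kappa_2$. On the tree, the two ends of an edge of $G'$ have conditionally independent $H_2$-components. Hence~\eqref{eq:iso} gives
\[
\mu^{(i)}=O(\rho),\qquad C_i(\mu,\mu)=\psi\Pi+O(\rho),\qquad Y_{ij}(\mu)=q\kappa_2(q-1)\psi^2+O(\rho).
\]
Write $M_i=C_i(m_1(x),\mu)$. Comparing the two expressions for $Y_{ij}$,
\begin{equation}\label{eq:compare}
\langle M_i,M_j\rangle_F=\frac{\kappa_2}{\kappa_1}(q-1)\psi^2+O(\rho).
\end{equation}

\smallskip\noindent\emph{Equality in Cauchy-Schwarz.}
We also have $C_i(m_1(x),m_1(x))=\psi\Pi+O(\rho)$. So the $q-1$ singular values of $M_i$ on $\1^\perp$ are at most $\psi+O(\rho)$. Since $\kappa_2/\kappa_1\ge1$, equation~\eqref{eq:compare} forces $\kappa_2/\kappa_1=1+O(\rho)$, and it forces all these singular values to be $\psi+O(\rho)$. The polar decomposition then gives an orthogonal map $O_i$ of $\1^\perp$ with
\[
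\frac qn\sum_{v\in V_i}|\mu_v-O_i\,m_1(x)_v|^2=O(\rho).
\]

On $V_i$, the empirical laws of $\mu_v$ and of $m_1(x)_v$ are both close to the law of $m$. By compactness, as $\rho\to0$ the map $O_i$ approaches the group of orthogonal maps that preserve this law.

That group consists of coordinate permutations. Indeed, the message from a child has different laws under different labels of its parent, because $\psi>0$. Roots of large degree therefore put every $\bar e_a$ in the support of $m$, and these are the only points of the support with maximal norm.

A nontrivial permutation on some $V_i$ would make $\|\mu-m_1(x)\|^2$ at least $4\psi/q$, up to an error that vanishes with $\rho$. This exceeds $\eps_0^2$. Hence every $O_i$ is close to the identity, and $x$ is isolated when $\rho$ is small.
\end{proof}

\section{Clustering: Proofs of Theorems~\ref{thm:dyn} and~\ref{thm:clusters}}\label{sec:clusters}

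Let $d>\dr(\lambda)$. If $\lambda$ is soft, take $\kappa_0=\lambda$. For colorings, Proposition~\ref{prop:hard} provides a soft $\kappa_0<0$ with $d>\dr(\kappa_0)$. By Proposition~\ref{prop:stable} we can choose a stable $d_0<d$, as close to $d$ as we like. Write $\phi_0=\phi(d_0,\kappa_0)>0$.

Use Section~\ref{sec:sprinkle} with background strength zero and an arbitrary background labelling with nearly equal groups. Take $\kappa_1=\kappa_2=\lambda$, and let the planted labelling play the role of $x$. Then $H_1=H_2$, and we write $m(x)$ for $m_1(x)$.

\begin{proof}[Proof of Theorem~\ref{thm:clusters}(i)--(iii)]
Fix $\zeta<\min\{\eps_0/2,\phi_0/4\}$, and let $\mathcal G$ be the set of labellings that are typical and isolated. The dilution is independent of the planted labelling given $G$. So Proposition~\ref{prop:isolate}, Lemma~\ref{lem:local} and Markov's inequality show that, with high probability, $\Gamma$ is tame and $\nu_G(\mathcal G)\ge1-e^{-cn}$.

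For $x,y\in\mathcal G$, the distance $\|m(x)-m(y)\|$ is either at most $\zeta$ or greater than $\eps_0$. The first alternative is thus an equivalence relation. Let the $\cC_j$ be its classes. By tameness, changing $cn$ labels moves $m$ by less than $\eps_0$ when $c$ is small. This proves (ii).

For large $R$ and small $\xi$, typicality puts both $\langle\bar x,m(x)\rangle$ and $\|m(x)\|^2$ within $\zeta$ of $\phi_0$. So for $x,y$ in the same class,
\begin{equation}\label{eq:center}
\langle\bar y,m(x)\rangle\ge\phi_0-2\zeta,\qquad\|m(x)\|^2\le\phi_0+\zeta .
\end{equation}
This proves (iii), with $\mu^j=m(x)$ for any fixed $x\in\cC_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
By reversibility, $A_n$ is nonincreasing and
\[
A_n(t)=\E\big\|\E[\bar X_{t/2}\mid G,X_0]\big\|^2 .
\]
Suppose that $d>\dr$. After each update the state has law $\nu_G$. By a union bound, with high probability the chain remains in $\mathcal G$ until time $e^{cn/2}$, and hence in a single cluster. By~\eqref{eq:center} and Cauchy-Schwarz,
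\[
A_n(t)\ge\frac{(\phi_0-2\zeta)^2}{\phi_0+\zeta}-o(1)\qquad\text{for }t\le e^{cn/2}.
\]
Letting $\zeta\to0$ and $d_0\uparrow d$ gives the lower bound, which is trivial if $d\le\dr$.

For the upper bound, fix $t$. In equilibrium the group sizes are $n/q+o(n)$, so the non-edges change the update probabilities by $o(1)$. By the localization in Appendix~\ref{app:local}, $A_n(t)$ converges to the autocorrelation of the dynamics on the tree. This tends to $\phi(d,\lambda)$ as $t\to\infty$, by Lemma~\ref{lem:dyn}(a). Monotonicity of $A_n$ finishes the proof.
\end{proof}

The same lower bound argument shows that (i)--(iii) keep $A_n(n)$ away from zero along any subsequence on which they hold with probability bounded below. This proves the last statement of Theorem~\ref{thm:clusters}.

\begin{proof}[Proof of Theorem~\ref{thm:clusters}(iv)]
Choose $d<d_1<\dc$. Split a block model of degree $d_1$ at random into $G$ and a remainder $G^+$. At most $e^{\gamma n}$ clusters of $G$ have measure above $e^{-\gamma n}$. For each of them, draw a labelling $y^j$ with independent marginals $\1/q+\mu^j_v$. If $\sigma\in\cC_j$, then $\langle\bar\sigma,\bar y^j\rangle\ge\phi_0/4$ with high probability.

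As in~\eqref{eq:mean}, the sum of $\bar y^j_u\cdot\bar y^j_v$ over the edges of $G^+$ estimates $\|\Pi\alpha(\sigma,y^j)\Pi\|_F^2$, after subtracting a known term and rescaling. Any fixed accuracy is achieved with exponentially high probability. For small $\gamma$, all the estimates are accurate at once. So whenever $\sigma$ lies in one of these clusters, the labelling with the largest estimate has $\|\Pi\alpha\Pi\|_F$ bounded below.

For a matrix with zero row and column sums, the maximum of the sums along permutations is at least a constant times the Frobenius norm. Indeed, these sums have mean zero and determine the matrix. The chosen labelling therefore has overlap bounded below. Since $d_1<\dc$, the probability that $\sigma$ lies in one of these clusters tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:er}]
Up to bounded factors, the Potts measure is $\nu_G$ reweighted by
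\[
f(x)=\exp\Big(\frac{dq\lambda n}2\,\Big|\frac1n\sum_v\bar x_v\Big|^2\Big)\le1 .
\]
Under $\P_n$ a posterior sample is marginally uniform, so the $\nu_G$-mean of $f$ is bounded away from zero in probability. Hence the Potts measure is at most $\nu_G$ times a factor that is bounded in probability. Properties (i)--(iv) pass to it, after decreasing $c$, and contiguity transfers them to $\Q_n$.
\end{proof}

\section{Monte Carlo from a random start: Proof of Theorem~\ref{thm:mc}}\label{sec:mc}

We give the proof for $\lambda>0$. For $\lambda<0$, reverse the order on the strengths. Condition on $\sigma$, whose groups have sizes $n/q+o(n)$, and use it as the background labelling. We work on the event that $\Gamma$ is tame.

\subsection{The random start is warm}
Let $L_\kappa(x)=\P(G\mid x,\kappa)/\Q_n(G)$. The sampler preserves the unnormalized measure $q^{-n}L_\kappa(x)\,\varpi(d\kappa)$. For small $\kappa$ we have $L_\kappa(x)\ge e^{-C|\kappa|n}$, and so $\int L_\kappa(x)\,\varpi(d\kappa)\ge e^{-o(n)}$ for every $x$. The initial law is therefore at most $e^{o(n)}$ times this measure. The same bound then holds at all times.

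Multiplying Poisson likelihoods gives
\begin{equation}\label{eq:anneal}
\P_n(G\mid\sigma)\,L_\kappa(x)\le C\exp\Big(\frac{q^2n}2\,d\lambda\kappa\,\|\Pi\alpha(\sigma,x)\Pi\|_F^2\Big)\,\P^{\sigma,x}_\kappa(G).
\end{equation}
This is the second moment computation of~\cite{BMNN} with two different strengths; compare~\cite{FP}. It has two consequences, each by a union bound over $t\le e^{cn}$ with $c$ small.

\begin{enumerate}
\item[(a)] Suppose that a property of $(\Gamma,x,\kappa)$ has probability at most $e^{-c'n}$, for every $\kappa$, when $x$ is uniform and $G\sim\P^{\sigma,x}_\kappa$. If $\eta$ is small compared with $c'$, then with high probability the sampler visits no $2\eta$-balanced state with that property. This is because the exponential in~\eqref{eq:anneal} is $e^{O(\eta^2n)}$.

\item[(b)] Suppose that $\kappa_3>0$ and $d\lambda\kappa_3<1$, and let $\eta$ be small. With high probability the sampler visits no state with $\kappa\le\kappa_3$ that is $2\eta$-balanced but not $\eta$-balanced. Indeed, a uniform $x$ has frequency matrix $\alpha$ with probability at most
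\[
\exp\Big(-(1-O(\eta))\,\frac{q^2n}2\,\|\alpha-\1\1^\top/q^2\|_F^2+o(n)\Big),
\]
which outweighs the exponential in~\eqref{eq:anneal}.
\end{enumerate}

An $\eta$-balanced labelling has overlap $O(\eta)$. If $d\lambda\kappa<1$ for every $\kappa\in I$, then (b) proves the theorem, since the chain starts balanced and takes small steps. Otherwise, we must show that $\hat\kappa_t$ cannot grow too large.

\subsection{The estimated strength cannot pass the reconstruction threshold}
Choose a soft $\kappa_1>\kr$ with $d\lambda\kappa_1<1$. Then $d>\dr(\kappa_1)$. Put $\kappa_0=\kappa_1$ and choose a stable $d_0<d$. We use Proposition~\ref{prop:isolate} twice, with the same $H_1$.

The \emph{coarse} application has equal strengths and $\zeta=\eps_0/4$. It gives $R_1$ and $\xi_1$. We take $R_1$ large enough that $\E|m^{R_1}-m|^2\le(\eps_0/8)^2$ on the tree.

Next choose $\kappa_2>\kappa_1$ close enough to $\kappa_1$ that the following hold.
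\begin{itemize}
\item We have $d\lambda\kappa_2<1$.
\item If $|\kappa-\kappa_1|\le2(\kappa_2-\kappa_1)$, a labelling that is $\xi_1/2$-typical for $\kappa$ is $\xi_1$-typical for $\kappa_1$.
\item With high probability, $\|m_1^{R_1}(y)-m_2^{R_1}(y)\|\le\eps_0/4$ for all $y$.
\end{itemize}
The last condition is possible because $H_1$ and $H_2$ differ in $O((\kappa_2-\kappa_1)n)$ edges.

The \emph{fine} application has this $\kappa_2$ and $\zeta<\kappa_2-\kappa_1$. It gives $R_2\ge R_1$ and $\xi_2$. Finally choose $\gamma$, $\xi$, $\eta$ and $c$, each small compared with all earlier constants, and put $\kappa_3=\kappa_2+\gamma$.

If $|\kappa-\kappa_1|\le\gamma$, then $\P^{\sigma,x}_\kappa\le e^{O(\gamma n)}\P^{\sigma,x}_{\kappa_1}$ on tame graphs. So by (a), Lemma~\ref{lem:local} and Proposition~\ref{prop:isolate}, the following hold with high probability. Whenever $t\le e^{cn}$ and $X_t$ is $2\eta$-balanced, it is $\xi$-typical for $\hat\kappa_t$. If in addition $|\hat\kappa_t-\kappa_1|\le\gamma$, then $X_t$ is isolated in both the coarse and the fine sense.

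A labelling typical for $\kappa$ has a fraction of monochromatic edges close to $(1+(q-1)\kappa)/q$. Hence $|\hat\kappa_0|\le\gamma$, and $\hat\kappa_t$ moves by at most $\gamma$ per step as long as the labellings are $2\eta$-balanced.

Let $t_1$ be the first time at which $X_t$ is not $\eta$-balanced or $\hat\kappa_t\ge\kappa_2$, and suppose that $t_1\le e^{cn}$. Then $y=X_{t_1}$ is $2\eta$-balanced and $\hat\kappa_{t_1}\le\kappa_3$. By (b), $y$ is in fact $\eta$-balanced. So $\hat\kappa_{t_1}\in[\kappa_2,\kappa_2+\gamma]$, and $y$ is $\xi_2$-typical for $\kappa_2$.

Let $t_0$ be the last earlier time with $\hat\kappa_t\le\kappa_1$, and put $x=X_{t_0}$. This labelling is isolated in both senses. Every $X_t$ with $t_0\le t\le t_1$ is $\xi_1$-typical for $\kappa_1$, and each step moves $m_1^{R_1}$ by at most $\eps_0/4$. Coarse isolation and induction on $t$ give
\[
\|m_1^{R_1}(y)-m_1^{R_1}(x)\|\le\eps_0/4 .
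\]
By typicality and the choice of $R_1$, both $\|m_1^{R_2}(x)-m_1^{R_1}(x)\|$ and $\|m_2^{R_2}(y)-m_2^{R_1}(y)\|$ are at most $\eps_0/4$. Together with the third condition on $\kappa_2$, this gives $\|m_2^{R_2}(y)-m_1^{R_2}(x)\|\le\eps_0$, which contradicts fine isolation.

So $t_1>e^{cn}$, and taking $\eta$ small compared with $\eps$ proves the theorem.\qed

\appendix
\section{Local statistics and local dynamics}\label{app:local}

\begin{lemma}\label{lem:tame}
A random multigraph whose multiplicities are dominated by independent $\mathrm{Poisson}(C/n)$ variables is tame with high probability, for a suitable $C_0=C_0(C)$.
\end{lemma}

\begin{proof}
The expected numbers of paths and cycles of length $\ell$ are at most $C^\ell n$ and $C^\ell$. Markov's inequality handles cycles and long paths, and Chebyshev's inequality handles paths of each fixed length. The probability that some $s$ vertices span at least $j>s$ edges is at most $(en/s)^s(C's/n)^j$. For $s\le n/C_0$ and $j>s+C_0s/\log(n/s)$, with $C_0$ large, this is at most $2^{-s}(s/n)^{1/4}$. The sum over $s$ tends to zero.
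\end{proof}

\begin{lemma}\label{lem:local}
Let $f$ be a bounded function of a ball of fixed radius in $(\Gamma,\sigma,x)$, where the vertices may carry additional independent marks. For each $\xi>0$ there are $\eta,c>0$ such that the following holds for all $\kappa\in I$, all $\eta$-balanced $x$ and large $n$. Under $\P^{\sigma,x}_\kappa$, the average of $f$ is within $\xi$ of its mean on the tree, except with probability $e^{-cn}$. The same bound holds for the event that $x$ is $\xi$-typical for $\kappa$.
\end{lemma}

\begin{proof}
The usual branching process coupling gives convergence of the mean as $n\to\infty$ and $\eta\to0$, uniformly in $\kappa$. Suppose first that $f$ vanishes on balls containing a vertex of degree above some constant. Changing one edge or one mark then changes the sum of $f$ by $O(1)$. Conditional on their Poisson number, the edges are independent, so McDiarmid's inequality applies. The general case follows by truncating $f$, and applying the result also to the indicator that no truncation occurs. For typicality, finitely many balls carry all but $\xi/4$ of the mass on the tree.
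\end{proof}

Consider heat-bath dynamics built from Poisson clocks and uniform variables at the vertices. The label of $v$ at time $T$ is determined by the data within distance $r$, unless the clocks ring in order along some path of length $r$ ending at $v$. Each path has probability at most $T^r/r!$ of doing so. On a Poisson tree or a tame graph, the average number of such paths is at most $C^r$. Thus labels at time $T$, and their conditional means, are local functions up to an error. That error is bounded by a local function whose mean vanishes as $r\to\infty$. This is the form in which we apply Lemma~\ref{lem:local} to the dynamics.

\begin{lemma}\label{lem:dyn}
Consider heat-bath dynamics with edge weights $K_\kappa$, where $\kappa$ is soft.
\begin{enumerate}
\item[(a)] On the Poisson tree, started from the broadcast, the dynamics is stationary and $m(X_t)=m(X_0)$ almost surely. Moreover, the conditional mean of $\bar e_{X_t(o)}$ given the tree and $X_0$ converges to $m(X_0)$ in $L^2$.
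\item[(b)] For all $T,\rho>0$ there is a $c>0$ such that, on any large tame graph, from any start, and for any field with $|\mu_v|\le1$,
\[
\P\big(|\langle\bar X_T-\E\bar X_T,\mu\rangle|>\rho\big)\le e^{-cn}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix the tree. The dynamics is a limit of finite-volume dynamics, so it is reversible for every Gibbs measure. Conditioning the broadcast on a tail event gives a Gibbs measure. Hence tail events are invariant, and so is $m$.

By the spectral theorem, the semigroup converges to the projection onto invariant functions. Let $f$ be invariant, so that $f(X_1)=f(X_0)$ almost surely. Condition on the clock at $v$ ringing in $[0,1]$ while those of its neighbors do not. Then $X_1$ still has the broadcast law, and $X_1(v)$ is a fresh sample given its neighbors. Since $K_\kappa$ is positive, $f$ does not depend on the label at $v$. This holds for every $v$, so $f$ is tail measurable. The projection of $\bar e_{\sigma_o}$ is therefore $m$.

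(b) Choose $r$ so that the localization error has mean at most $\rho/10$. By tameness, we may discard a fraction $\rho/10$ of the vertices so that the rest have balls of radius $r+1$ of bounded size. The local approximations and their error bounds at the remaining vertices are functions of independent variables, each of which affects boundedly many terms. McDiarmid's inequality applies.
\end{proof}

\section{Hard constraints}\label{app:hard}

\begin{proposition}\label{prop:hard}
Let $q\ge3$ and $\dr(\lambda_*)<\df$. If $d>\dr(\lambda_*)$, then $d>\dr(\kappa)$ for some soft $\kappa<0$.
\end{proposition}

Choose $\dr(\lambda_*)<d_-<d_+<\min\{d,\df\}$. We first show that, below freezing, the posterior is rarely close to a point mass.

\begin{lemma}\label{lem:tail}
Let $p=\1/q+m$ be the root posterior for colorings at degree $d_+$. Then $Y=-\log(1-\max_ap(a))$ has all exponential moments.
\end{lemma}

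\begin{proof}
The posteriors $p_w$ of the children satisfy $p(a)\propto\prod_w(1-p_w(a))$. So $p$ is a point mass exactly when every other color is the point mass of some child. The probability of this solves the equation defining $\df$, and is therefore zero. Thus $Y<\infty$ almost surely.

For $y\ge\log2$, Bayes' rule and symmetry give $\P(Y>y)\le2\,\P(p(1)>1-e^{-y}\mid\sigma_o=1)$. On the latter event, for both $a=2$ and $a=3$,
\[
y<-\log p(a)\le\log q+N\log2+Z_a,\qquad Z_a=\sum_{w:\,p_w(a)>1/2}Y_w ,
\]
where $N$ is the number of children. Given $\sigma_o=1$, the $p_w$ form a Poisson process with intensity at most $2d_+$ times the law of $p$. The variables $Z_2$ and $Z_3$ use disjoint parts of it, so they are independent.

Put $M_t=\E e^{s\min(Y,t)}$. For $y\le t$, Chernoff's bound gives
\begin{equation}\label{eq:boot}
\P(Y>y)\le2\,\P(\log q+N\log2>y/10)+2e^{4d_+(M_t-1)}e^{-1.8sy}.
\end{equation}
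If $s\le1$ and $M_t\le2$, the right side is at most $Ce^{-1.8sy}$, with $C$ independent of $s$ and $t$. Then, for any $B>0$,
\[
M_t-1\le se^B\int_0^{B/s}\P(Y>y)\,dy+2Ce^{-0.8B}.
\]
This is less than $1/2$ if we take $B$ large and then $s$ small. By continuity in $t$, we get $M_\infty\le2$. Finally, \eqref{eq:boot} with $t=\infty$ shows that an exponential moment of order $s$ implies one of order $1.5s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
We trade a little signal strength for a little degree, by a differential inequality in the style of~\cite{AG}. Take a tree with parameters $(s,\kappa)$, where $s\in[d_-,d_+]$ and $\kappa\in[\lambda_*,\lambda_*/2]$, and cut it at depth $R$. At each vertex of depth $R$, observe the tail of an independent coloring tree of degree $d_-$ rooted there. Let $\Phi_R(s,\kappa)$ be the mean squared norm of the centered root posterior. Then
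\[
\Phi_R(d_-,\lambda_*)=\Phi_0(s,\kappa)=\phi_-:=\phi(d_-,\lambda_*)>0 .
\]

Each of these experiments is a degradation of the coloring experiment at degree $d_+$. To see this, delete subtrees at random, and replace some of the others by independent copies. Now consider the likelihood $\ell$ in~\eqref{eq:bayes} of a subtree with posterior $p$. It satisfies $\ell(a)\ge q|\kappa|(1-p(a))$. The function $\sum_a(1-p(a))^{-2}$ is convex, so Lemma~\ref{lem:tail} gives $\E(\min_a\ell(a))^{-2}\le C$, uniformly in $R$, $s$ and $\kappa$.

Let $\chi=\E\sum_{|w|<R}\|\Sigma_w\|_F^2$, with covariances conditional on the present observations. If $\Phi_j\ge\phi_-$ for all $j<R$, then the Mecke formula and the calculation in~\eqref{eq:gain} give $\partial_s\Phi_R\ge c\chi$.

To vary $\kappa$, write $\Phi_R$ as the maximum of $\E[2\bar e_{\sigma_o}\cdot f-|f|^2]$ over estimators $f$, and hold the optimal $f$ fixed. Increasing $\kappa$ cuts each edge at rate $1/|\kappa|$, making the subtree below it independent of the rest. Cutting an edge below $w$ loses the gain $\E|m^{+w}-m|^2$. It also costs the mean of $|m^{+w}-m|^2$ under an independent subtree. By~\eqref{eq:bayes}, and since $Z\ge\min_a\ell(a)$, both terms are at most $C\|\Sigma_w\|_F^2$. The Mecke formula now gives $\partial_\kappa\Phi_R\ge-C'\chi$, as a lower one-sided derivative. This suffices, because $\Phi_R$ is a supremum of uniformly Lipschitz functions.

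By induction on $R$, the function $\Phi_R$ is nondecreasing along the segment $(s,\kappa)=(d_-+C't/c,\ \lambda_*+t)$, for $t$ in an interval that does not depend on $R$. So $\Phi_R\ge\phi_-$ along this segment. The labels at depth $R$ are at least as informative as our observations. Hence $\phi(s,\kappa)\ge\phi_->0$ for some soft $\kappa<0$ and some $s\le d_+<d$.
\end{proof}

\end{document}
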